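# On finite index subgroups of ${\rm Out}\,F_g$ acting on a connected sum of 3-manifolds $S^2\times S^1$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every outer automorphism of the free group $F_g$ is induced by a homeomorphism of the connected sum $H_g$ of $g$ copies of $S^2\times S^1$. We prove that, for $g\ge5$, no subgroup $\Gamma$ of finite index of ${\rm Out}\,F_g$ lifts to a group of homeomorphisms of $H_g$. In fact there is not even an $H_g$-bundle over $B\Gamma$ with the corresponding monodromy. The same holds for the mapping class group of every closed orientable 3-manifold with at least ten prime summands. For the proof we close up the universal covering to a 3-sphere, in which the group has to move a Cantor set in a prescribed way, and then apply the Borsuk–Ulam theorem.

*Key words and phrases:* 3-manifold, outer automorphism group of a free group, Nielsen realization, section problem, space of ends

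## 1. Introduction

Manifolds are connected and orientable. Group-actions are by homeomorphisms, and bundles are locally trivial topological bundles.

Let $M$ be a closed manifold with fundamental group $\pi$, and let ${\rm Mod}\,M$ be the group of isotopy classes of its orientation-preserving homeomorphisms. A subgroup $\Gamma$ of ${\rm Mod}\,M$ or of ${\rm Out}\,\pi$ is *realizable* if its inclusion is induced by an action of $\Gamma$ on $M$. For closed surfaces, all finite groups of mapping classes are realizable ([K]). On the other hand, in large genus no subgroup of finite index is realizable by diffeomorphisms (Morita [Mo]), and the whole mapping class group is not realizable by homeomorphisms (Markovic [Ma]). See [MT] for a survey of such problems.

For ${\rm Out}\,F_g$ the role of the surface is played by $H_g=\sharp_g(S^2\times S^1)$, since ${\rm Mod}\,H_g\to{\rm Out}\,F_g$ is surjective with finite kernel ([L]). This surjection splits ([BBP]), which leaves the problem of lifting ${\rm Out}\,F_g$, or large subgroups of it, to actual transformations of $H_g$. Zimmermann [Z] proved that, for $g\ge15$, a finite subgroup realized by orientation-preserving diffeomorphisms has order at most $24g(g-1)$. As ${\rm Out}\,F_g$ has a subgroup of order $2^gg!$, the whole group does not lift. Further results on finite groups of mapping classes of reducible 3-manifolds are in [CT] and [BT]; see also the survey [B].

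All these obstructions come from torsion, and ${\rm Out}\,F_g$ has torsion-free subgroups of finite index. To our knowledge, the analogue of Morita's theorem has not been decided for any $g\ge3$, even for smooth actions. We prove it for $g\ge5$, for topological actions and in a stronger form.

Call $\Gamma$ *weakly realizable* if there is an $M$-bundle over the classifying space $B\Gamma$ whose monodromy is the inclusion of $\Gamma$. A realizable group is weakly realizable, by the bundle $E\Gamma\times_\Gamma M$. Our main result, proved in section 4, is the following.

**Theorem 1.** *i) For $g\ge5$, no subgroup of finite index of ${\rm Out}\,F_g$ is realizable, or even weakly realizable, on $H_g$. More generally, this holds for the $d$-manifold $\sharp_g(S^{d-1}\times S^1)$ whenever $d\ge3$ and $g\ge d+2$.*

*ii) Let $M$ be a closed 3-manifold with $k$ prime summands $S^2\times S^1$ and $l$ other prime summands. If $2k+l\ge10$, then no subgroup of finite index of ${\rm Mod}\,M$ is weakly realizable.*

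So, for these 3-manifolds, $B{\rm Homeo}^+(M)\to B{\rm Mod}\,M$ has no section over any finite covering. For a surface of genus at least two this map is a homotopy equivalence, so the obstruction is of a different kind from those of Morita and Markovic.

The proof also applies to many subgroups of infinite index. Let $J_c$ be the subgroup of ${\rm Out}\,F_g$ inducing trivial outer automorphisms of the largest nilpotent quotient of class $c$ of $F_g$. Thus $J_1$ is the Torelli subgroup, and the groups $J_c$ form the Johnson filtration.

**Corollary.** *No subgroup of finite index of $J_1$ is weakly realizable on $H_g$ if $g\ge5$. If $g\ge9$, the same is true for every $J_c$.*

The proof has a parallel in [Z]. There $H_g$ is cut along an invariant system of 2-spheres, and the pieces are closed up to 3-spheres, the 0-handles. The stabilizer of a 0-handle has to permute the attaching points of the 1-handles as prescribed by an action on a graph, and few permutation actions fit into $S^3$.

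A subgroup of finite index preserves no sphere system. We close up the universal covering to a 3-sphere by adding the ends of $F_g$ (section 2). We then use a system of partial conjugations, each of which contracts some ends and fixes others (section 3). Section 4 shows that this system does not fit into $S^3$ either.

Commuting families of partial conjugations are familiar from [MM]. Our use of the Borsuk–Ulam theorem is modelled on the topological Radon theorem ([BB]). An embedding obstruction of this type was applied to ${\rm Out}\,F_g$ in [BKK], for the different problem of proper actions on contractible manifolds.

For $g\le2$ the group ${\rm Out}\,F_g$ is virtually free, so it has a realizable subgroup of finite index. Our argument needs five free factors, and the cases $g=3$ and $g=4$ remain open.

## 2. The sphere associated to the universal covering

Let $\pi$ be a finitely generated group and $\pi\cup\Lambda$ its compactification by the space $\Lambda$ of ends. This is a compact metrizable space, independent of the finite generating set, and we fix a metric on it. Left multiplications and automorphisms of $\pi$ extend to homeomorphisms. Multiplying a sequence on the right by a fixed element does not change its limit in $\Lambda$. Referring to a Cayley graph, the definition of the topology gives two further properties:

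**(E1)** For each $\varepsilon>0$ there is a finite set $K\subset\pi$ such that every subset of $\pi-K$ spanning a connected subgraph has diameter less than $\varepsilon$.

**(E2)** Two subsets of $\pi$ which are separated by a finite set have no common limit point in $\Lambda$.

Now let $\pi$ be the fundamental group of a closed smooth $d$-manifold $M$, with universal covering $\tilde M$. Any orbit map identifies $\Lambda$ with the space of ends of $\tilde M$, independently of the orbit. We write $\hat M=\tilde M\cup\Lambda$ for the end compactification. The following is well known.

**Proposition 1.** *If $M=\sharp_g(S^{d-1}\times S^1)$ with $d\ge3$, or if $M$ is any closed 3-manifold, then $\hat M$ is homeomorphic to $S^d$.*

*Proof.* In the first case $M$ is the quotient of the domain of discontinuity of a Schottky group in $S^d$, and $\Lambda$ is its limit set.

In the second case, by geometrization each prime summand has universal covering $S^3$, $S^2\times\mathbb R$ or $\mathbb R^3$ (see [AFW]). The manifold $\tilde M$ is assembled from copies of these, with locally finite families of disjoint balls removed, in the pattern of a tree. Hence it is exhausted by compact punctured 3-spheres $K_n\subset{\rm int}\,K_{n+1}$. By the Schoenflies theorem, each component of $K_{n+1}-{\rm int}\,K_n$ is a punctured 3-sphere, attached to $K_n$ along a single 2-sphere. So we can embed the $K_n$ successively into $S^3$, with complementary balls of diameter less than $1/n$. The points outside the image of $\tilde M$ correspond to the nested sequences of complementary balls, that is, to the ends. ∎

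The construction just made resembles that of a 0-handle, applied to larger and larger pieces of $\tilde M$. As for the attaching points in [Z], the motion of the added points is determined by the algebra:

**Observation.** Let $f$ be a homeomorphism of $\tilde M$ which induces the automorphism $\varphi$ of the covering group $\pi$ by conjugation. Then the extension of $f$ to $\hat M$ coincides with $\varphi$ on $\Lambda$, because $f(c\cdot e)=\varphi(c)\cdot f(e)$ for $c\in\pi$ and $e\in\tilde M$.

We need this for bundles. Suppose that $\pi$ has trivial center. Let $T$ be a finite connected complex, with fundamental group $R$ acting on the universal covering $\tilde T$. For an $M$-bundle $E\to T$ the image of $\pi_2T\to\pi$ is central, so there is an extension
$$1\to\pi\to\pi_1E\to R\to1.$$
The associated homomorphism $R\to{\rm Out}\,\pi$ is the *outer monodromy* of the bundle.

**Proposition 2.** *Suppose that $\hat M\cong S^d$, and that the outer monodromy of an $M$-bundle over $T$ lifts to a homomorphism $\rho:R\to{\rm Aut}\,\pi$ whose image fixes an end $x_\infty$. Then there is a bundle $Y\to T$ with fiber $\mathbb R^d$, together with a continuous map*
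$$\tilde T\times(\Lambda-\{x_\infty\})\to Y,\qquad(b,x)\mapsto[b,x],$$
*which covers $\tilde T\to T$, is injective for each fixed $b$, and satisfies*
$$[hb,\rho(h)x]=[b,x]\quad\hbox{for all }h\in R.$$

*Proof.* Each $h\in R$ has a unique preimage $\tilde h\in\pi_1E$ which acts on $\pi$ by conjugation as $\rho(h)$. The map $h\mapsto\tilde h$ is a homomorphism. So $R$ acts by bundle maps on the universal covering $\tilde E$, which is an $\tilde M$-bundle over $\tilde T$.

Use local trivializations of $\tilde E$ lifted from those of $E$. The transition functions are then lifts of continuous families of homeomorphisms of the compact manifold $M$. Nearby members of such a family of lifts are uniformly close in a lifted Riemannian metric. Hence they extend to continuous families of homeomorphisms of $\hat M$ which are locally constant on $\Lambda$. Adding the ends to each fiber therefore gives an $S^d$-bundle $\hat E\to\tilde T$ with an action of $R$.

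For $b\in\tilde T$ and $x\in\Lambda$ put $\iota(b,x)=\lim c_n\cdot e$, where $e\in\tilde E$ is any point over $b$ and $c_n\in\pi$ converges to $x$. For fixed $b$ this identifies $\Lambda$ with the ends of the fiber. In the above trivializations it is locally independent of $b$, so $\iota$ is continuous. As in the Observation,
$$\tilde h\cdot\iota(b,x)=\iota(hb,\rho(h)x).$$
In particular the section $\iota(\,\cdot\,,x_\infty)$ is $R$-invariant, and it is locally constant in our trivializations. Remove it and divide by $R$. This gives $Y$, and $[b,x]$ is the class of $\iota(b,x)$. ∎

The fibers of $Y$ have no preferred linear structure, but one can still take weighted means in them.

**Lemma 1.** *Let $Y\to T$ be an $\mathbb R^d$-bundle over a finite complex, and $I$ a finite set. To weights $t_i\ge0$ with sum 1 and points $y_i$ of one fiber $(i\in I)$ one can assign continuously a point $\mu(t;(y_i))$ of this fiber, with the following property: if $y_i=y$ whenever $t_i>0$, then $\mu(t;(y_i))=y$.*

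*Proof.* Choose trivializations over open sets $U_1,\dots,U_n$ covering $T$. Choose continuous functions $\lambda_\alpha:T\to[0,1]$ with support in $U_\alpha$ such that $\max_\alpha\lambda_\alpha=1$ everywhere. For $\alpha=1,\dots,n$ in turn, replace each $y_i$ by
$$(1-\lambda_\alpha)\,y_i+\lambda_\alpha\sum_jt_jy_j,$$
computed in the trivialization over $U_\alpha$; outside $U_\alpha$ do nothing. Each step is continuous. After a step with $\lambda_\alpha=1$ all the points coincide, and they do not move again. Let $\mu$ be their final value. If all points of positive weight are equal to $y$, these points never move, so $\mu=y$. ∎

## 3. A system of partial conjugations

Let $I=\{0,1,\dots,d+1\}$ and let
$$\pi=B_0*B_1*\dots*B_{d+1}$$
be a free product of finitely generated groups, with given elements $a_i\in B_i$ of infinite order. Note that $\pi$ has trivial center. We generate $\pi$ by a union of finite generating sets of the $B_i$ containing the $a_i$. By (E1), the limits
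$$x_i=\lim_{n\to\infty}a_i^n\quad(i\in I),\qquad x_\infty=\lim_{n\to\infty}a_0^{-n}$$
exist in $\Lambda$. **We assume that $x_\infty\ne x_0$.**

Let $\mathcal S$ be the set of nonempty proper subsets of $I$. For $\sigma\in\mathcal S$, let $B_\sigma$ be the free product of the $B_i$ with $i\in\sigma$, and put $a_\sigma=a_{\min\sigma}$. Define an automorphism $\gamma_\sigma$ of $\pi$ by
$$\gamma_\sigma(c)=a_\sigma c\,a_\sigma^{-1}\quad(c\in B_\sigma),\qquad\gamma_\sigma(c)=c\quad(c\in B_i,\ i\notin\sigma).$$
Every $\gamma_\sigma$ fixes $a_0$, and hence $x_\infty$. Replacing all $a_i$ by $a_i^r$, with $r\ge1$, replaces all $\gamma_\sigma$ by $\gamma_\sigma^r$ and preserves our assumptions. This will take care of subgroups of finite index.

Call $\sigma$ and $\tau$ *compatible* if they are disjoint or one contains the other. In this case $\gamma_\sigma$ and $\gamma_\tau$ commute. This is clear for disjoint sets. If $\sigma\subset\tau$, both automorphisms are trivial on the $B_i$ with $i\notin\tau$. Moreover $\gamma_\sigma$ preserves $B_\tau$ and fixes $a_\tau$, since either $\min\tau\notin\sigma$ or $a_\sigma=a_\tau$. So on $B_\tau$ it commutes with conjugation by $a_\tau$.

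Let $T\subset(\mathbb R/\mathbb Z)^{\mathcal S}$ be the union of the coordinate tori belonging to families of pairwise compatible sets. Its fundamental group $R$ has one generator for each $\sigma\in\mathcal S$, and its defining relations say that compatible generators commute. So $\sigma\mapsto\gamma_\sigma$ defines a homomorphism
$$\rho:R\to{\rm Aut}\,\pi.$$
Let $C$ be the cone of all $m\in[0,\infty)^{\mathcal S}$ whose support consists of pairwise compatible sets. For an integral point $m\in C$ we write $\gamma^m=\prod\gamma_\sigma^{m_\sigma}$.

Let $P\subset\pi$ be the monoid of positive words in the $a_i$; distinct words represent distinct elements. For $\sigma\subset I$, let $\Lambda_\sigma$ be the compact set of ends which are limits of positive words in the $a_i$ with $i\in\sigma$.

**Lemma 2.** *i) The diameter of $w\Lambda_I$ tends to zero as the length of $w\in P$ tends to infinity.*

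*ii) If $\sigma$ and $\tau$ are disjoint, then so are $\Lambda_\sigma$ and $\Lambda_\tau$. Moreover $x_\infty\notin\Lambda_I$.*

*iii) Let $m\in C$ be integral, and let $\sigma_1\supset\dots\supset\sigma_n$ be the members of its support which contain $i$. Then*
$$\gamma^m(x_i)=a_{\sigma_1}^{m_{\sigma_1}}\cdots a_{\sigma_n}^{m_{\sigma_n}}\,x_i.$$

*Proof.* i) The set $wP$ spans a connected subgraph, and it misses any given finite set if $w$ is long enough. By (E1) the diameter of its closure tends to zero, and this closure contains $w\Lambda_I$.

ii) The vertex 1 separates elements whose normal forms begin in different factors $B_i$. So the first assertion follows from (E2).

The closure of $a_0^nP$ contains $x_0$. By the proof of i) we can fix $n$ so large that it does not contain $x_\infty$. Every other positive word has the form $a_0^jw$, where $0\le j<n$ and $w$ is empty or begins with some $a_i$, $i\ne0$. For fixed $j$, the vertex $a_0^j$ separates these words from the negative powers of $a_0$. By (E2) they do not accumulate at $x_\infty$.

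iii) Since the factors of $\gamma^m$ commute, we may apply first those with $i\notin\sigma$, which fix $a_i$. Then we apply those of $\sigma_n,\dots,\sigma_1$, in this order. At each step the current image of $a_i$ lies in the subgroup which is being conjugated. So $\gamma^m(a_i)=wa_iw^{-1}$, where $w$ is the displayed word. Taking powers and passing to the limit gives $\gamma^m(x_i)=wx_i$. ∎

**Example.** For $d=1$ one sees directly that this system does not fit into $\mathbb R^d$. Suppose that $\Lambda-\{x_\infty\}$ is embedded in a line, and that the $\gamma_\sigma$ extend to homeomorphisms of the line. One of $x_0,x_1,x_2$ lies between the other two, say $x_k$ between $x_i$ and $x_j$, with $i<j$. Now $\gamma_{\{i,j\}}$ fixes $x_i$ and $x_k$, while its powers move $x_j$ towards $x_i$. This is impossible.

In higher dimensions the Borsuk–Ulam theorem takes the place of the order of the line, and gives the following.

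**Theorem 2.** *Let $\pi$, $T$ and $\rho$ be as above, and let $M$ be a closed smooth $d$-manifold with fundamental group $\pi$ and $\hat M\cong S^d$. Then there is no $M$-bundle over $T$ whose outer monodromy is induced by $\rho$.*

## 4. Proofs of the theorems

*Proof of Theorem 2.* Suppose that there is such a bundle. Let $Y\to T$ and $[b,x]$ be given by Proposition 2, and $\mu$ by Lemma 1. We shall construct maps $S^d\to\mathbb R^d$, depending on an integer $N$, which for large $N$ identify no pair of antipodal points.

*Step 1: sections over the cone.* Fix a point of $\tilde T$ over $0\in T$. For each family $\mathcal L\subset\mathcal S$ of pairwise compatible sets, the projection of $\mathbb R^{\mathcal L}$ to its coordinate torus lifts to a based map $\mathbb R^{\mathcal L}\to\tilde T$. This lift is equivariant with respect to $\mathbb Z^{\mathcal L}\to R$, and the lifts agree on common subspaces. For $m\in C$, let $\beta(m)\in\tilde T$ be the image of $-m$. We obtain continuous maps
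$$y_i:C\to Y,\qquad y_i(m)=[\beta(m),x_i]\qquad(i\in I).$$
Write $m=\lfloor m\rfloor+\{m\}$, taking integral and fractional parts in each coordinate. By the equivariance in Proposition 2,
$$y_i(m)=[\,\beta(\{m\}),\ \gamma^{\lfloor m\rfloor}(x_i)\,].\tag{1}$$
Here $\beta(\{m\})$ lies in a compact subset of $\tilde T$ independent of $m$. By Lemma 2, $\gamma^{\lfloor m\rfloor}(x_i)$ lies in the compact subset $\Lambda_I$ of $\Lambda-\{x_\infty\}$.

*Step 2: a sphere of parameters.* Consider the $d$-sphere
$$S=\Big\{v\in\mathbb R^I:\ \sum v_i=0,\ \sum v_i^2=1\Big\}.$$
For $v\in S$ put
$$p_i(v)=\frac{\max(v_i,0)}{\max_jv_j},\qquad\sigma(v)=\{i:p_i(v)>0\},\qquad\tau(v)=\{i:p_i(v)>1/2\}.$$
The largest of the $p_i(v)$ is 1 and the smallest is 0. The sets $\sigma(v)$ and $\sigma(-v)$ are disjoint.

For $\sigma\in\mathcal S$ define the continuous function
$$s_\sigma(v)=\max\Big(0,\ \min_{i\in\sigma}p_i(v)-\max_{i\notin\sigma}p_i(v)\Big).$$
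This is the length of the interval of those $u\in(0,1)$ for which $\{i:p_i(v)>u\}=\sigma$. Hence the support of $s(v)=(s_\sigma(v))$ is a chain of at most $d+1$ subsets of $\sigma(v)$. The levels $u\le1/2$ give sets containing $\tau(v)$, so
$$\sum_{\sigma\supseteq\tau(v)}s_\sigma(v)\ \ge\ \frac12.\tag{2}$$

For a positive integer $N$ put
$$m_N(v)=N\,\big(s(v)+s(-v)\big).$$
Its support consists of a chain in $\sigma(v)$ and a chain in $\sigma(-v)$. So $m_N$ is a continuous map $S\to C$, and $m_N(-v)=m_N(v)$.

Let $i\in\tau(v)$. The members of the support of $m_N(v)$ which contain $i$ all belong to the first chain. The largest among them are those containing the whole of $\tau(v)$. So Lemma 2 iii) and (2) give a positive word $w$ of length at least $N/2-(d+1)$, depending on $N$ and $v$ but not on $i$, such that
$$\gamma^{\lfloor m_N(v)\rfloor}(x_i)\ \in\ w\Lambda_I\cap\Lambda_{\sigma(v)}\qquad\hbox{for all }i\in\tau(v).\tag{3}$$

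*Step 3: the Borsuk–Ulam theorem.* Let $t_i(v)$ be the weights with sum 1 which are proportional to $\max(p_i(v)-1/2,\,0)$. They are continuous in $v$, and positive exactly for $i\in\tau(v)$. Define a continuous map $f_N:S\to Y$ by
$$f_N(v)=\mu\big(t(v);\,(y_i(m_N(v)))_{i\in I}\big).$$
Then $(m_N(v),f_N(v))$ is a point of the pullback of $Y$ along $C\to\tilde T\to T$. Since $C$ is contractible, this pullback is a trivial bundle $C\times\mathbb R^d$. Projection to the second factor gives a continuous map $S\to\mathbb R^d$. By the Borsuk–Ulam theorem, it takes the same value at some pair $v_N,-v_N$. As $m_N(v_N)=m_N(-v_N)$, it follows that
$$f_N(v_N)=f_N(-v_N).\tag{4}$$

*Step 4: the limit.* Let $N$ tend to infinity, and abbreviate $m_N(v_N)$ by $m_N$. After passing to a subsequence we may assume that:

- the sets $\sigma^\pm=\sigma(\pm v_N)$ and $\tau^\pm=\tau(\pm v_N)$ do not depend on $N$;
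- the weights $t(\pm v_N)$ converge to weights $t^\pm$, which vanish outside $\tau^\pm$;
- the points $\beta(\{m_N\})$ converge to some $b\in\tilde T$;
- for each $i\in I$, the ends $\gamma^{\lfloor m_N\rfloor}(x_i)$ converge to some $\xi_i\in\Lambda_I$.

By (3) and Lemma 2 i), all $\xi_i$ with $i\in\tau^+$ are equal to one point $\xi^+\in\Lambda_{\sigma^+}$. In the same way, all $\xi_i$ with $i\in\tau^-$ are equal to one point $\xi^-\in\Lambda_{\sigma^-}$. By (1) and Lemma 1,
$$\lim f_N(\pm v_N)=\mu\big(t^\pm;([b,\xi_i])_{i\in I}\big)=[b,\xi^\pm].$$
So (4) gives $[b,\xi^+]=[b,\xi^-]$, and hence $\xi^+=\xi^-$. But $\sigma^+$ and $\sigma^-$ are disjoint, so this contradicts Lemma 2 ii). ∎

*Proof of Theorem 1.* In both parts $\hat M$ is a sphere, by Proposition 1.

i) Since $g\ge d+2$, we can write $F_g=B_0*\dots*B_{d+1}$ with nontrivial factors. Choose nontrivial elements $a_i\in B_i$. In a free group, the positive and the negative powers of a nontrivial element converge to different ends, so $x_0\ne x_\infty$.

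Let $\Gamma$ have finite index in ${\rm Out}\,F_g$. After replacing the $a_i$ by a common power, we may assume that $\Gamma$ contains the classes of all $\gamma_\sigma$. The resulting homomorphism $R\to\Gamma$ is induced by a map $T\to B\Gamma$. If $\Gamma$ were weakly realizable, the pullback to $T$ of the corresponding bundle would contradict Theorem 2.

ii) Since $2k+l\ge10$, we can write $M=M_0\sharp\cdots\sharp M_4$, where each $M_i$ is $S^2\times S^1$ or has at least two prime summands. Then $B_i=\pi_1M_i$ is infinite cyclic or a nontrivial free product $B_i'*B_i''$. In the first case let $a_i$ be a generator. In the second case let $a_i$ be the product of a nontrivial element of $B_i'$ and one of $B_i''$. In a Cayley graph adapted to these finer splittings, the vertex 1 separates the positive from the negative powers of $a_0$. So $x_0\ne x_\infty$.

Up to an inner automorphism, $\gamma_\sigma$ fixes $B_\sigma$ and conjugates the other factors by $a_\sigma^{-1}$. So its outer class is induced by a slide homeomorphism of $M$, which drags the summand $\sharp_{i\notin\sigma}M_i$ around a loop in the complementary summand (see [Mc]).

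Let $\Gamma$ have finite index in ${\rm Mod}\,M$. For some $r\ge1$ there are elements $\phi_\sigma\in\Gamma$ inducing the classes of the $\gamma_\sigma^r$. The kernel $K$ of ${\rm Mod}\,M\to{\rm Out}\,\pi$ is the finite group generated by the twists along 2-spheres ([Mc], [HW, section 2]). If $\sigma$ and $\tau$ are compatible, conjugation by $\phi_\sigma$ permutes the finite coset $\phi_\tau K$. Hence $\phi_\sigma^n$ commutes with $\phi_\tau$ for $n=|K|!$.

So $\sigma\mapsto\phi_\sigma^n$ defines a homomorphism $R\to\Gamma$. Its composition with $\Gamma\to{\rm Out}\,\pi$ is induced by the homomorphism $\rho$ belonging to the elements $a_i^{rn}$. As in i), Theorem 2 shows that $\Gamma$ is not weakly realizable. ∎

*Proof of the Corollary.* The proof of Theorem 1 i), with $d=3$, uses only that $\Gamma$ contains a positive power of the class of each $\gamma_\sigma$. These classes always lie in $J_1$, which gives the first assertion.

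If $g\ge9$, choose $B_0,\dots,B_3$ of rank at least two and $B_4$ infinite cyclic. For $i\le3$ choose $a_i\ne1$ in the $(c+1)$-st term of the lower central series of $B_i$. Then $\gamma_{\{4\}}$ is the identity, and all other $\gamma_\sigma$ act trivially on the nilpotent quotient of class $c$. So all their classes lie in $J_c$, which gives the second assertion. ∎
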